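\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\la}[1]{\langle#1\rangle}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
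\DeclareMathOperator{\RePart}{Re}
\title[K-energy on log canonical pairs]{Minimizers of the K-energy\protect\\and cscK metrics on log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a K\"ahler class on a log canonical pair contains a singular metric of constant scalar curvature whenever its K-energy is coercive. Such metrics are exactly the minimizers of the K-energy, and they are unique up to automorphisms. We obtain them as limits of approximate proximal points, which are constructed by a degree argument and controlled along $\e$-geodesics. The potentials may be unbounded, and no compactness of the sublevel sets of the K-energy is needed.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Chen and Cheng proved that a compact K\"ahler manifold has a constant scalar curvature K\"ahler (cscK) metric in every class where the K-energy is coercive \cite{CC21I,CC21II}. Moduli theory asks for the same statement on singular varieties. Odaka's theorem \cite{Oda13} shows how general the singularities have to be: a normal $\mathbb Q$-Gorenstein K-semistable variety is log canonical. The limit is reached already among canonically polarized varieties. So far the theory of Chen and Cheng has been carried to Kawamata log terminal (klt) singularities. We treat the log canonical case.

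We first fix the terminology. Let $X$ be a compact connected normal K\"ahler space of dimension $n$, and let $B$ be an effective $\mathbb Q$-divisor such that $(X,B)$ is log canonical. Put $X^\circ:=X_{\rm reg}\setminus\supp B$, and let $d\leq1/2$ be the truncated distance to $X\setminus X^\circ$. A smooth metric on $K_X+B$ defines a volume form $\mu$ on $X^\circ$. Its Ricci form $\theta:=-dd^c\log\mu$ extends to a smooth form on $X$. The mass of $\mu$ is finite exactly when the pair is klt.

Fix a K\"ahler form $\omega$ on $X$, of volume $V$. For $u$ in the space $\cE^1$ of $\omega$-psh functions of finite energy we write
\begin{equation*}
 \omega_u:=\omega+dd^cu,\qquad \MA(u):=V^{-1}\omega_u^n,\qquad F_u:=\log\frac{\MA(u)}{\mu}.
\end{equation*}
The K-energy of the pair is
\begin{equation*}
 M(u):=H(u)-J_\theta(u),\qquad H(u):=\int F_u\MA(u).
\end{equation*}
The twisted energies $J_\eta$ are recalled in Section~\ref{sec:prelim}; in particular $J_\omega$ is Aubin's $I-J$. We call $M$ \emph{coercive} if $M\geq cJ_\omega-C$ for some $c>0$. We call $\omega_\varphi$ a \emph{singular cscK metric} if $\varphi\in\cE^1$, if $\omega_\varphi$ is a smooth K\"ahler metric on $X^\circ$ with
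\begin{equation*}
 S(\omega_\varphi)=\bar S:=-nV^{-1}c_1(K_X+B)\cdot[\omega]^{n-1},
\end{equation*}
and if for every $\delta>0$ there is $C_\delta$ with
\begin{equation}\label{eq:growth}
 F_\varphi\leq C_\delta-\delta\log d.
\end{equation}
Condition \eqref{eq:growth} ties the metric to the coefficients of $B$. It holds for conical metrics, for metrics of Poincar\'e type, and for the K\"ahler--Einstein metrics of \cite{BG14}. Here is the main result.

\begin{thm}\label{thm:main}
Let $(X,B)$ be a log canonical pair and $\omega$ a K\"ahler form on $X$.
\begin{enumerate}
\item If $M$ is coercive, the class of $\omega$ contains a singular cscK metric. It is enough that $M$ has a minimizing sequence along which $J_\omega$ is bounded.
\item A potential $\varphi\in\cE^1$ minimizes $M$ if and only if $\omega_\varphi$ is a singular cscK metric. In this case $\abs\varphi+\abs{F_\varphi}\leq C_\delta-\delta\log d$ for every $\delta>0$.
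\item Two singular cscK metrics in the class of $\omega$ differ by an element of the identity component of $\Aut(X,B)$.
\end{enumerate}
\end{thm}

The weaker hypothesis in (1) is also necessary, by (2). It holds when $M$ is invariant under a group of automorphisms and coercive modulo that group. We do not prove that existence implies coercivity, and we do not determine the asymptotics of the metric near $X\setminus X^\circ$.

We review the earlier work. On a smooth manifold with $B=0$, the theorem is due to Berman--Berndtsson \cite{BB17}, Berman--Darvas--Lu \cite{BDL20} and Chen--Cheng \cite{CC21II}. Pan, T\^o and Trusiani \cite{PTT23} proved existence on smoothable klt varieties. Boucksom--Jonsson--Trusiani \cite{BJT24} and Pan--T\^o \cite{PT24} treated klt varieties with a resolution of Fano type. Recently Liu \cite{Liu26} obtained existence on general klt varieties, and Fang--Han--Xia \cite{FHX26} identified coercivity with uniform K-stability in the projective klt case.

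Our interest is in pairs which are not klt. Berman and Guenancia \cite{BG14} constructed the K\"ahler--Einstein metric in the class $c_1(K_X+B)$ when this class is ample. For a reduced divisor on a manifold, Sz\'ekelyhidi \cite{Sze06} conjectured a stability criterion, and Auvray \cite{Auv17} developed the geometry of metrics of Poincar\'e type. Xiao \cite{Xiao26} proved convexity of the K-energy in the presence of cusps along divisors. We know of no earlier existence theorem for general log canonical pairs outside the canonical class. Corollary~\ref{cor:canonical} gives an explicit open set of such classes.

The klt arguments depend on the density of $\mu$ being in $L^p$ for some $p>1$. This is what makes sets of bounded entropy compact and what bounds the potentials. For a log canonical pair the entropy need not be bounded below, and the solutions are in general unbounded. Moreover, the smooth functionals which approximate $M$ on a resolution are not convex.

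We follow the method by which Hisamoto \cite{His26} determined the infimum of the Calabi functional. He replaces the Calabi flow by the minimizer of a proximal functional, and he approximates this minimizer by smooth solutions of an elliptic system. The solutions come from Leray--Schauder degree, and an energy comparison along $\e$-geodesics supplies the a priori bound. We apply this scheme to
\begin{equation}\label{eq:proximal}
 M(u)+\tau^{-1}\cJ(u,\psi_0),
\end{equation}
where $\cJ(\cdot,\psi_0)$ is the $I-J$ functional based at $\psi_0$. We use $\cJ$ in place of the squared $L^2$-distance because coercivity controls only the first moment. The same penalty appears in \cite{BDL20} and in the Ricci iteration \cite{Zha25}.

The scheme suits the problem for two reasons. First, a degree argument needs no invertible linearization. We may therefore replace $\mu$ by a finite measure $e^{\beta\rho}\mu$, where $\rho$ is comparable to $\log d$. This restores compactness at the cost of convexity. Second, the velocity of an $\e$-geodesic from $\varphi\leq0$ to a bounded potential is bounded \emph{below}, however negative $\varphi$ may be. The error caused by $\beta\rho$ has the sign for which this one-sided bound is enough. The resulting comparison, Proposition~\ref{prop:comparison}, is the main step. With the estimates of Sections~\ref{sec:C0} and~\ref{sec:higher}, which are uniform in $\beta$, it lets us pass to the limit $\beta\to0$, $\tau\to\infty$.

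\medskip
\noindent{\bfseries AI disclosure.}
This paper was written by an AI system. It has not been refereed.

\section{Preliminaries on log canonical pairs and K\"ahler potentials}\label{sec:prelim}
\subsection{Energy functionals}
We may assume $X^\circ\neq X$. Fix a projective log resolution $Y\to X$ which is an isomorphism over $X^\circ$, such that $Y\setminus X^\circ=\bigcup D_i$ is a simple normal crossing divisor. We pull everything back to $Y$, where $\omega$ is semipositive and big. The class $[\omega]-\sum c_i[D_i]$ is K\"ahler for suitable $c_i>0$. So we can choose norms $\abs{s_i}\leq1$ of the defining sections such that
\begin{equation*}
 \rho:=\sum c_i\log\abs{s_i}^2\leq-1,
\end{equation*}
and such that $\omega+dd^c\rho$ agrees on $X^\circ$ with a K\"ahler form $\omega_Y$ on $Y$. The function $\rho$ is comparable to $\log d$. After scaling $\mu$, we have
\begin{equation*}
 \mu=\prod\abs{s_i}^{2a_i}dV,\qquad a_i\geq-1,
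\end{equation*}
for a smooth volume form $dV$ of mass one. If $a_i>0$, then $D_i$ is exceptional. All $L^p$-norms refer to $dV$. Fix $\Lambda\geq1$ with $\pm\theta\leq\Lambda\omega$.

For a smooth closed form $\eta$ with $\pm\eta\leq C\omega$, put $\bar\eta:=nV^{-1}[\eta]\cdot[\omega]^{n-1}$ and
\begin{align*}
 E(u)&:=\frac1{(n+1)V}\sum_{k=0}^n\int u\,\omega_u^k\wedge\omega^{n-k},\\
 E_\eta(u)&:=\frac1V\sum_{k=0}^{n-1}\int u\,\eta\wedge\omega_u^k\wedge\omega^{n-1-k},\qquad J_\eta:=E_\eta-\bar\eta E.
\end{align*}
The differential of $J_\eta$ at $u$ is $(\tr_u\eta-\bar\eta)\MA(u)$, and $J_\omega(u)=E(u)-\int u\MA(u)$. We also use
\begin{equation*}
 I(u,v):=\int(u-v)(\MA(v)-\MA(u)),\qquad
 \cJ(u,v):=J_\omega(u)+\int v\MA(u)-E(v).
\end{equation*}
If $\sup u=0$, we put $e(u):=\int(-u)\MA(u)$. This number bounds $-E(u)$ and each $V^{-1}\int(-u)\omega_u^k\wedge\omega^{n-k}$. Moreover
\begin{equation}\label{eq:e}
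 e(u)\leq(n+1)J_\omega(u)+C,\qquad \abs{J_\eta(u)}\leq C(1+J_\omega(u)).
\end{equation}

\begin{prop}[{\cite[Sections 1--2]{BBEGZ19}, \cite{DDL18}; see also \cite[Section 1]{BJT24}}]\label{prop:E1}\noindent
\begin{enumerate}
\item We have $0\leq(n+1)^{-1}I\leq\cJ\leq I$, and $I$ satisfies the triangle inequality up to a constant factor.
\item For potentials with supremum zero, $u_k\to u$ strongly if and only if $I(u_k,u)\to0$. The functionals $E$, $E_\eta$ and $e$ are strongly continuous.
\item Two points of $\cE^1$ are joined by a psh geodesic, which depends continuously on them. Along it $E$ is affine and $J_\omega$ is bounded.
\end{enumerate}
\end{prop}

We often use $\cJ\geq0$ in the form
\begin{equation}\label{eq:dual}
 \int(-v)\MA(u)\leq J_\omega(u)-E(v).
\end{equation}

\subsection{Entropy}
The measure $(-\rho)^{-n-1}\mu$ is finite. Let $\mu_0$ be its normalization, and let $H_0(u)\geq0$ be the entropy of $\MA(u)$ relative to $\mu_0$. Then
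\begin{equation}\label{eq:H}
 H(u)=H_0(u)-(n+1)\int\log(-\rho)\MA(u)+\text{const}.
\end{equation}
We measure the size of a potential by $\cK:=H_0+J_\omega$.

\begin{lem}[Compare \cite{BG14}]\label{lem:entropy}
For every $\delta>0$ we have $H\geq H_0-\delta J_\omega-C_\delta$. The functional $M$ is strongly lower semicontinuous.
\end{lem}
\begin{proof}
For $0<a<1$ the function $v=-(-\rho)^a$ is $\omega$-psh, and $\{v<-t\}$ has capacity $O(t^{-1/a})$. Hence $v\in\cE^1$ when $a$ is small \cite{GZ17}. By \eqref{eq:dual}, $\int(-\rho)^a\MA(u)\leq J_\omega(u)+C$. This gives the inequality. It also shows that $\log(-\rho)$ is uniformly integrable along a strongly convergent sequence. Finally, $H_0$ is lower semicontinuous for weak convergence of measures.
\end{proof}

We call $\psi$ \emph{standard} if $\sup\psi=0$ and $\MA(\psi)$ is a smooth positive volume form on $Y$. Such a potential is bounded, and it is smooth on $X^\circ$ \cite[Theorem 5.1]{BEGZ10}.

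\begin{lem}\label{lem:density}
Let $u\in\cE^1$ with $\sup u=0$.
\begin{enumerate}
\item Let $u_k$ be bounded potentials with $\sup u_k=0$ and $\MA(u_k)\leq b_k\MA(u)+f_kdV$, where $b_k\to1$ and $\norm{f_k}_{L^2}\to0$. Then $u_k\to u$ strongly, and $\MA(u_k)\to\MA(u)$ in total variation.
\item If $H(u)<\infty$, there are standard $u_k$ as in $(1)$ with $H(u_k)\to H(u)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Convergence in total variation follows by comparing masses. The $u_k$ are bounded in $L^2$, so \eqref{eq:dual} gives
\begin{equation*}
 J_\omega(u_k)\leq b_kJ_\omega(u)+\abs{b_k-1}e(u_k)+o(1).
\end{equation*}
By \eqref{eq:e}, $\limsup J_\omega(u_k)\leq J_\omega(u)$. Also $\limsup\int u\MA(u_k)\leq\int u\MA(u)$, because $u$ is upper semicontinuous. Therefore $\cJ(u_k,u)\to0$.

(2) Write $\MA(u)=f\,dV$. Since $F_u$ is $\MA(u)$-integrable, the entropies of the normalized measures $1_{\{f\leq k\}}f\,dV$ tend to $H(u)$. Each of these bounded densities is a bounded almost everywhere limit of smooth positive densities. Entropy and $L^2$-norm converge along such limits, so a diagonal sequence works.
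\end{proof}

\subsection{Approximation in K\"ahler classes}
Put $\omega_j:=\omega+j^{-1}\omega_Y$, and let $\cH_j$ be its space of smooth K\"ahler potentials. For an $\omega_j$-psh function, the symbols $V$, $\MA$, $E$, $E_\eta$, $\bar\eta$, $e$ and $\cK$ are understood relative to $\omega_j$. In particular $J_\omega$ is replaced by $J_{\omega_j}$ in $\cK$, \eqref{eq:e} and \eqref{eq:dual}, and these inequalities hold uniformly in $j$.

\begin{prop}[{\cite{EGZ08,DP10}}]\label{prop:kolodziej}
Let $p>1$. A bounded $\omega_j$-psh solution of $\MA(u)=f\,dV$ exists for every probability density $f\in L^p$. Its oscillation is bounded in terms of $p$ and $\norm f_{L^p}$, independently of $j$.
\end{prop}

\begin{lem}[{Di Nezza--Guedj--Lu \cite{DGL21}}]\label{lem:skoda}
If $u\in\cH_j$, $\sup u=0$ and $e(u)\leq K$, then $\int e^{-Au}dV\leq C(A,K)$ for every $A>0$.
\end{lem}
\begin{proof}
For $A\geq1$, let $v$ be the largest $\omega_j$-psh function below $Au$. The measure $\MA(v)$ is carried by $\{v=Au\}$ and is at most $A^n\MA(u)$. Hence $\sup v\geq\int v\MA(v)\geq-A^{n+1}K$. Skoda's theorem gives $\alpha>0$, independent of $j$, with $\int e^{-\alpha(v-\sup v)}dV\leq C$. Now use $v\leq Au$ and let $A$ vary.
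\end{proof}

The first part of the next lemma is an estimate of Di Nezza and Lu \cite{DL17}.

\begin{lem}\label{lem:barrier}
Let $\sigma$ be either $0$ or $\rho$. Fix $p>1$, $N$ and $K$. Consider potentials $u\in\cH_j$ with
\begin{equation*}
 \sup u=0,\quad e(u)\leq K,\quad \MA(u)\leq e^{-N\sigma}f\,dV,\quad\norm f_{L^p}\leq K.
\end{equation*}
\begin{enumerate}
\item For every $\delta>0$ we have $u\geq\delta\sigma-C_\delta$, with $C_\delta$ independent of $j$ and $u$.
\item Suppose that such potentials $u_k\in\cH_{j_k}$, with $j_k\to\infty$, converge in $L^1$ to $u_\infty$. Then, for every $\delta>0$, $u_k\geq u_\infty+\delta(\sigma-1)$ for large $k$.
\item Suppose also that $u_\infty$ is a smooth K\"ahler potential on $X^\circ$, and that $\MA(u_k)=b_k\MA(u_\infty)$ on open sets exhausting $X^\circ$, with $b_k\to1$. Then $u_k\to u_\infty$ in $C^\infty_\loc(X^\circ)$.
\end{enumerate}
\end{lem}
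\begin{proof}
Let $\delta<1/2$. Let $v\leq\delta\sigma$ be $(1-\delta)\omega_j$-psh, and put $U=\{u<v\}$. We claim that $u\geq v-C_0\delta$ if the volume of $U$ is less than a constant depending on $\delta$. Here $C_0$ does not depend on $\delta$.

On $U$ we have $\MA(u)\leq\tilde f\,dV$ with $\tilde f=e^{-Nu/\delta}f$. Fix $1<q<q'<p$. By Lemma~\ref{lem:skoda}, $\tilde f$ is bounded in $L^{q'}$. So $h=2\delta^{-n}1_U\tilde f$ has $L^q$-norm at most one when $U$ is small. Proposition~\ref{prop:kolodziej} gives an $\omega_j$-psh function $w$ with $-C_0\leq w\leq0$ and $\MA(w)\geq h\,dV$. On $\{u<v+\delta w\}\subset U$ we have $\MA(v+\delta w)\geq2\MA(u)$. By the comparison principle this set has $\MA(u)$-measure zero. Since $\MA(u)$ is a volume form, $u\geq v+\delta w$, which proves the claim.

For (1), take $v=\delta\sigma-L$ with $L$ large. For (2), use (1) to choose $L$ with $\sigma-2u_\infty\leq L-1$, and take $v=(1-2\delta)u_\infty+\delta\sigma-\delta L$. Then $v\leq u_\infty-\delta$, so the volume of $\{u_k<v\}$ tends to zero. The claim gives $u_k\geq u_\infty+\delta(\sigma-L-C_0)$, and $\delta$ is arbitrary.

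In (3), convergence is locally uniform on $X^\circ$ by (2) and Hartogs' lemma. Multiply the local potentials of the metrics by suitable constants tending to one. They then solve the same Monge--Amp\`ere equation as the smooth limit. Savin's theorem \cite[Theorem 1.1]{Sav07} gives an interior $C^{2,\alpha}$-bound for solutions uniformly close to a smooth elliptic solution. Schauder estimates complete the proof.
\end{proof}

We say that uniformly bounded $\omega_j$-psh functions $u_j$ converge \emph{tightly} to $u$ if $u_j\to u$ in $L^1$ and $u_j\geq u-o(1)$ uniformly. By Hartogs' lemma they then converge in capacity. Hence $\MA(u_j)$, $E(u_j)$, $E_\eta(u_j)$ and $\int u_j\MA(u_j)$ converge to the corresponding quantities for $u$ \cite[Chapter 4]{GZ17}.

Suppose that the densities of $\MA(u_j)$, with $u_j\in\cH_j$ and $\sup u_j=0$, are bounded in $L^p$ and converge almost everywhere. By Lemma~\ref{lem:barrier} with $\sigma=0$ and by uniqueness, $u_j$ converges tightly to the solution of the limiting equation. For a standard $\psi$, we denote by $\psi^j\in\cH_j$ the solution of $\MA(\psi^j)=\MA(\psi)$ with $\sup\psi^j=0$. Then $\psi^j\to\psi$ tightly and in $C^\infty_\loc(X^\circ)$. We put $L_\psi:=1+\sup_j\norm{\psi^j}_{C^0}$.

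\section{Proximal functionals}\label{sec:proximal}
Let $\cR$ be the set of $\varphi\in\cE^1$ with $\sup\varphi=0$ such that $\omega_\varphi$ is smooth and K\"ahler on $X^\circ$ and \eqref{eq:growth} holds. Consider a bounded function $g$, smooth on $X^\circ$, and a smooth closed form $\eta$ with $\pm\eta\leq C\omega$. We call $(g,\eta)$ \emph{admissible} if $\theta+dd^cg\geq\eta$ on $X^\circ$. We put
\begin{align*}
 M_{g,\eta}(u)&:=H(u)+\int g\MA(u)-J_\eta(u),\\
 Q(\varphi)&:=\Delta_\varphi(F_\varphi+g)-\tr_\varphi\eta+\bar\eta\qquad(\varphi\in\cR),
\end{align*}
where $\Delta_\varphi=\tr_\varphi dd^c$. Thus $Q$ is the formal gradient of $M_{g,\eta}$. For $(g,\eta)=(0,\theta)$ we recover $M$, and $Q=\bar S-S$. By Lemma~\ref{lem:density}, the infimum of $M_{g,\eta}$ may be computed over standard potentials.

Fix $\tau\geq1$ and a standard $\psi_0$. For $0\leq s\leq1$ we put
\begin{equation}\label{eq:path}
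 g:=\tau^{-1}\psi_0,\qquad\eta_s:=s(\theta+\Lambda\omega)-(\Lambda+\tau^{-1})\omega,\qquad M_s:=M_{g,\eta_s}.
\end{equation}
These pairs are admissible, because
\begin{equation*}
 \theta+dd^cg-\eta_s=(1-s)(\theta+\Lambda\omega)+\tau^{-1}\omega_{\psi_0}.
\end{equation*}
Up to a constant, $M_1$ is the proximal functional \eqref{eq:proximal}.

\begin{lem}\label{lem:path}
If $M$ is bounded below, there are $c,C>0$, depending on $\tau$ and $\psi_0$, such that $M_s\geq c\cK-C$ for all $s\in[0,1]$.
\end{lem}
\begin{proof}
We have $M_1\geq\tau^{-1}J_\omega-C$. Lemma~\ref{lem:entropy} gives $M_0\geq\Lambda J_\omega-C$. Since $M_s=(1-s)M_0+sM_1$, we get $M_s\geq\tau^{-1}J_\omega-C$. Combine this with $M_s\geq H_0-C(1+J_\omega)$, which follows from the same lemma and \eqref{eq:e}.
\end{proof}

\section{The $\e$-geodesic and energy comparison}\label{sec:comparison}
\subsection{A truncated K-energy}
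Given $\gamma_0,\gamma_1\in\cH_j$ and $\e>0$, there is a smooth path $\gamma_t\in\cH_j$ joining them with
\begin{equation*}
 \bigl(\ddot\gamma-\abs{\partial\dot\gamma}^2_{\gamma_t}\bigr)\MA(\gamma_t)=\e\,dV.
\end{equation*}
It converges uniformly to the psh geodesic as $\e\to0$; see \cite{Chen00} and \cite[Theorem 1.1]{GL10}. The path is convex in $t$. It lies above the subsolution $\gamma_0+t\inf(\gamma_1-\gamma_0)-C\e t(1-t)$, where $C$ depends on $j$ and $\gamma_0$. As in \cite[Section 5]{His26}, this gives
\begin{equation}\label{eq:velocity}
 \inf(\gamma_1-\gamma_0)-C\e\leq\dot\gamma_0\leq\gamma_1-\gamma_0.
\end{equation}
A symmetric bound holds at $t=1$.

Write $t=\RePart w$ on a cylinder, and let $\Omega=\omega_j+dd^c\gamma$ be the K\"ahler form on its product with $Y$. For a $(1,1)$-form $\xi$ on the product, define a top-degree form $\la\xi$ on each slice by
\begin{equation*}
 \xi\wedge\Omega^n=V\la\xi\wedge dt\wedge d^ct.
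\end{equation*}
Then $\la\xi=\e(\tr_\Omega\xi)dV$. Integration along $Y$ gives, for smooth $\Phi(x,t)$,
\begin{equation}\label{eq:second}
 \frac{d^2}{dt^2}\int\Phi\MA(\gamma_t)=\int\la{dd^c\Phi},\qquad
 \frac{d^2}{dt^2}E_\eta(\gamma_t)=\int\la\eta,\qquad\frac{d^2}{dt^2}E(\gamma_t)=\e.
\end{equation}

We regularize only the zeros of $\mu$:
\begin{equation*}
 \mu_j^+:=\prod_{a_i>0}(\abs{s_i}^2+j^{-1})^{a_i}dV,\qquad
 \mu_j:=\prod_{a_i<0}\abs{s_i}^{2a_i}\mu_j^+.
\end{equation*}
Thus $\mu_j\geq\mu$ and $\mu_j\geq\mu_j^+$.

Following Berman--Berndtsson \cite{BB17} and Chen--Li--P\u aun \cite{CLP16}, we truncate the logarithmic density from below. We need a particular cutoff. Let $\tilde\chi$ be smooth and convex, equal to $0$ on $(-\infty,-2]$ and to $x+1$ on $[0,\infty)$. Put
\begin{equation*}
 \chi(x):=\int_0^\infty e^{-y}\tilde\chi(x-y)dy.
\end{equation*}
Then $\chi$ is convex and vanishes on $(-\infty,-2]$. We have $\chi+\chi'=\tilde\chi$ and $0\leq\chi'\leq\tilde\chi'\leq1$. As $x\to\infty$, $\chi(x)-x$ decreases to $0$ and $\chi'(x)$ increases to $1$.

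Fix an admissible $(g,\eta)$ and $\lambda>0$ with $\eta\leq\lambda\omega$. For $0<r\leq1$ and $A>0$, put $\hat\eta:=\eta-r\omega$ and
\begin{align*}
 F&:=\log(\MA(\gamma_t)/\mu_j),& W&:=F+g+r\rho+\lambda\gamma+A,\\
 \Phi&:=\chi(W)-\lambda\gamma-A,& m(t)&:=\int\Phi\MA(\gamma_t)-J_{\hat\eta}(\gamma_t).
\end{align*}
Since $F$ is bounded above, $\chi(W)$ vanishes near $\bigcup D_i$. So $\Phi$ is smooth on $Y\times[0,1]$.

\begin{lem}\label{lem:almost}
For every $L$ there is a sequence $\delta_j(L)\to0$ with the following property. If $\abs{\gamma_0},\abs{\gamma_1}\leq L$, then $\int_0^1\max\{-m'',0\}dt\leq\delta_j(L)$ for all sufficiently small $\e$.
\end{lem}
\begin{proof}
By \eqref{eq:velocity}, $\gamma$ and $\dot\gamma$ are bounded in terms of $L$ when $\e$ is small.

The Ricci form of $\Omega$ is the pull-back of $\varrho:=\Ric(dV)$. Also $\abs{dw}^2_\Omega$ is a constant multiple of $\MA(\gamma_t)/dV$. Bochner's formula for the holomorphic form $dw$ bounds $\Delta_\Omega\log\abs{dw}_\Omega^2$ below by the Ricci curvature in the direction normal to the slice. This curvature is $\tr_\Omega\varrho-\tr_{\gamma_t}\varrho$. Hence, over $X^\circ$,
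\begin{equation}\label{eq:bochner}
 \la{dd^cF}\geq\la{\Ric(\mu_j)}-\e(\tr_{\gamma_t}\varrho)dV.
\end{equation}
Here $\Ric(\mu_j)=\theta-\sum_{a_i>0}a_i\alpha_i$, with $\alpha_i=dd^c\log(1+j^{-1}\abs{s_i}^{-2})$. The form $\alpha_i$ extends to a smooth representative of $c_1(D_i)$, and
\begin{equation}\label{eq:alpha}
 \alpha_i\geq-\frac{C}{1+j\abs{s_i}^2}\omega_Y\geq-\frac{C'\abs\rho}{\log j}\omega_Y.
\end{equation}
For the last inequality, distinguish whether $\abs{s_i}^2\geq j^{-1/2}$ or not. So for large $C$ the form
\begin{equation*}
 \kappa:=\sum_{a_i>0}a_i\alpha_i+\frac{C\abs\rho}{\log j}\omega_Y
\end{equation*}
is semipositive, and $\Ric(\mu_j)\geq\theta-\kappa$.

By convexity of $\chi$,
\begin{equation*}
 dd^c\Phi\geq\chi'(W)dd^c(F+g+r\rho)+(1-\chi'(W))\lambda(\omega_j-\Omega).
\end{equation*}
Where $\chi'(W)\neq0$ we have $dV\leq C_j\MA(\gamma_t)$, with $C_j$ independent of $\e$. So the last term of \eqref{eq:bochner} contributes $O(\e)$ after integration. The term $\la\Omega=(n+1)\e\,dV$ does the same. We have $\theta+dd^c(g+r\rho)\geq\hat\eta$ and $\lambda\omega_j\geq\hat\eta$. Thus \eqref{eq:second} gives
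\begin{equation*}
 m''\geq-\int\la\kappa-C_j\e.
\end{equation*}

It remains to show that $\int_0^1\!\int\la\kappa\,dt\to0$ uniformly. Extend $\gamma$ to $t<0$ and $t>1$ by $\gamma_0-Ct$ and $\gamma_1+C(t-1)$, where $C\geq\sup\abs{\dot\gamma}$. The extension is $\omega_j$-psh and locally bounded in terms of $L$. The Chern--Levine--Nirenberg inequality then bounds both $\int_0^1\!\int\abs\rho\la{\omega_Y}dt$ and $\int\abs\rho\tr_{\gamma_t}\omega_Y\MA(\gamma_t)$ by a constant $C_L$. By \eqref{eq:second} and \eqref{eq:alpha},
\begin{equation*}
 \int_0^1\!\!\int\la{\alpha_i}dt=\Bigl[\int\dot\gamma\tr_{\gamma_t}\alpha_i\MA(\gamma_t)\Bigr]_0^1
 \leq C_L\Bigl(D_i\cdot[\omega_j]^{n-1}+\frac1{\log j}\Bigr).
\end{equation*}
If $a_i>0$, then $D_i$ is exceptional, so $D_i\cdot[\omega_j]^{n-1}\to0$.
\end{proof}

Suppose $\gamma_1=\psi^j$ for a standard $\psi$. Then $F+r\rho\leq F_\psi$ at $t=1$. Since $\chi$ increases and $\chi(x)-x$ decreases, at $t=1$ we have
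\begin{equation*}
 \Phi\leq F_\psi+g+(\chi-\mathrm{id})(F_\psi+A-C).
\end{equation*}
It follows that
\begin{equation}\label{eq:endpoint}
 \limsup_{j\to\infty}m(1)\leq M_{g,\eta}(\psi)+rJ_\omega(\psi)+o_A(1),
\end{equation}
where $o_A(1)\to0$ as $A\to\infty$, independently of $r$.

\subsection{Energy comparison}
We write $Q^-=\max\{-Q,0\}$. Only this part of the gradient enters the comparison.

\begin{prop}\label{prop:comparison}
Let $(g,\eta)$ be admissible, let $\varphi\in\cR$, and let $\psi$ be standard. Then
\begin{equation*}
 M_{g,\eta}(\varphi)\leq M_{g,\eta}(\psi)+\int_{X^\circ}(L_\psi-\varphi)\,Q(\varphi)^-\MA(\varphi).
\end{equation*}
\end{prop}
\begin{proof}
\emph{Step 1. Smooth approximation.} Take smooth cutoffs $0\leq\zeta_k\leq1$, compactly supported in $X^\circ$ and equal to one on $\{\rho\geq-k\}$. Let $u_{k,j}\in\cH_j$ solve
\begin{equation*}
 \MA(u_{k,j})=b_{k,j}\bigl(\zeta_k\MA(\varphi)+(1-\zeta_k)\mu_j^+\bigr),\qquad\sup u_{k,j}=0,
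\end{equation*}
where $b_{k,j}$ normalizes the mass. For fixed $k$, these potentials are bounded by some $L_k\geq L_\psi$, and they converge tightly to a potential $u_k$. By Lemma~\ref{lem:density}(1), $u_k\to\varphi$ strongly.

Choose $j=j(k)\to\infty$ fast, and put $\varphi_k:=u_{k,j(k)}$. We can arrange that $\delta_{j(k)}(L_k)\to0$, that $\varphi_k\to\varphi$ in $L^1$, and that $E$, $E_\eta$, $E_\omega$ and $e$ converge to their values at $\varphi$. By \eqref{eq:growth}, Lemma~\ref{lem:barrier} applies with $\sigma=\rho$. Hence $\varphi_k\to\varphi$ in $C^\infty_\loc(X^\circ)$. Note also that
\begin{equation}\label{eq:Fk}
 \log(\MA(\varphi_k)/\mu_j)\leq\max\{F_\varphi,0\}+1\qquad(k\gg1).
\end{equation}

\emph{Step 2. The initial slope.} Fix $r$ and $A$. Take the $\e$-geodesic from $\varphi_k$ to $\psi^j$, with $\e$ small, and put $v=\dot\gamma_0$. Both ends are nonpositive, so \eqref{eq:velocity} gives
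\begin{equation}\label{eq:onesided}
 0\leq v+L_\psi\leq L_\psi-\varphi_k.
\end{equation}
In this step, traces, Laplacians and integrals refer to $\varphi_k$. At $t=0$ we have $\dot W=\Delta v+\lambda v$. Integrating by parts and using $\chi+\chi'=\tilde\chi$, we find $m'(0)=\int vR\MA(\varphi_k)$, where
\begin{equation*}
 R=\Delta\tilde\chi(W)-\ell-\lambda(1-\chi'(W)),\qquad
 \ell=\lambda\Delta\varphi_k+\tr\hat\eta-\bar{\hat\eta}.
\end{equation*}
The function $\ell$ has mean zero, so $\int R\MA(\varphi_k)\leq0$. Moreover $\ell\leq C$, since $\hat\eta\leq\lambda\omega_j$. Put $Q_k=\Delta(F+g)-\tr\eta+\bar\eta$. Since $\omega+dd^c\rho\geq0$ and $\bar\omega\leq n$,
\begin{equation*}
 \Delta W=Q_k+\ell+r\tr(\omega+dd^c\rho)-r\bar\omega\geq Q_k+\ell-rn.
\end{equation*}
Convexity of $\tilde\chi$ and the inequality $\chi'\leq\tilde\chi'$ now give
\begin{equation*}
 R\geq-R_k,\qquad R_k:=\tilde\chi'(W)Q_k^-+rn+C(1-\chi'(W)),
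\end{equation*}
with $C$ independent of $k$, $r$ and $A$. By \eqref{eq:onesided},
\begin{equation*}
 m'(0)\geq\int(v+L_\psi)R\MA(\varphi_k)\geq-\int(L_\psi-\varphi_k)R_k\MA(\varphi_k).
\end{equation*}
Lemma~\ref{lem:almost} therefore yields
\begin{equation}\label{eq:mk}
 m(0)\leq m(1)+\int(L_\psi-\varphi_k)R_k\MA(\varphi_k)+\delta_{j(k)}(L_k).
\end{equation}

\emph{Step 3. The limit.} By \eqref{eq:Fk} and \eqref{eq:growth}, we have $W\leq C_{r,A}+r\rho/2$ at $t=0$. So $\chi(W)$, $\chi'(W)$ and $\tilde\chi'(W)$ are supported in a compact subset of $X^\circ$ independent of $k$. The integrals containing them converge by Step~1. The remaining terms of \eqref{eq:mk} are energies, and they converge too. Put $W_r=F_\varphi+g+r\rho+\lambda\varphi+A$. Using \eqref{eq:endpoint}, we obtain
\begin{align*}
 \int(\chi(W_r)&-\lambda\varphi-A)\MA(\varphi)-J_{\hat\eta}(\varphi)
 \leq M_{g,\eta}(\psi)+rJ_\omega(\psi)+o_A(1)\\
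 &+\int(L_\psi-\varphi)\bigl(Q(\varphi)^-+rn+C(1-\chi'(W_r))\bigr)\MA(\varphi).
\end{align*}
Let $r\to0$. By monotone convergence and $\chi(x)\geq x$, the limit of the left-hand side is at least $M_{g,\eta}(\varphi)$. Then let $A\to\infty$. The term with $1-\chi'$ tends to zero by dominated convergence, because $\varphi$ has finite energy.
\end{proof}

\subsection{Convexity}
The next statement is needed only for uniqueness.

\begin{prop}\label{prop:convex}
Along a psh geodesic $u_t$ in $\cE^1$ we have $M(u_t)\leq(1-t)M(u_0)+tM(u_1)$.
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:entropy} and~\ref{lem:density} and Proposition~\ref{prop:E1}(3), we may assume that $u_0$ and $u_1$ are standard. Let $\gamma^j$ be the $\e_j$-geodesic from $u_0^j$ to $u_1^j$. We take $\e_j$ so small that Lemma~\ref{lem:almost} applies and $\gamma^j$ is within $1/j$ of the psh geodesic.

The path $u_t$ is a subgeodesic for $\omega_j$, so $\gamma^j\geq u-o(1)$. Every $L^1$-limit of $\gamma^j$ is a subgeodesic for $\omega$ lying below $(1-t)u_0+tu_1$, hence below $u_t$. The paths are uniformly Lipschitz in $t$, so $\gamma^j_t\to u_t$ tightly for each $t$.

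Take $(g,\eta)=(0,\theta)$. We have $\Phi\geq F+r\rho$, and $\int\abs\rho\MA(\gamma_t^j)\leq C$ by the Chern--Levine--Nirenberg inequality. The finite measures $(-\rho)^{-n-1}\mu_j$ converge to $(-\rho)^{-n-1}\mu$, and relative entropy is jointly lower semicontinuous. So the decomposition \eqref{eq:H} gives $\liminf_jm(t)\geq M(u_t)-Cr$. Apply Lemma~\ref{lem:almost}, and use \eqref{eq:endpoint} at both ends. Then let $r\to0$ and $A\to\infty$.
\end{proof}

\section{A priori $C^0$-estimates with logarithmic weights}\label{sec:C0}
For $0<\beta\leq1$ define smooth volume forms
\begin{equation*}
 \mu_{\beta,j}:=\prod(\abs{s_i}^2+j^{-1})^{a_i+\beta c_i}dV.
\end{equation*}
They converge to $e^{\beta\rho}\mu$ as $j\to\infty$. In this section and the next, $\varphi\in\cH_j$ satisfies $\sup\varphi=0$ and
\begin{equation}\label{eq:system}
 \MA(\varphi)=e^{G-g}\mu_{\beta,j},\qquad\Delta_\varphi G=\tr_\varphi\eta-\bar\eta.
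\end{equation}
Here $g$ and the closed form $\eta$ are smooth on $Y$, and we assume
\begin{equation}\label{eq:data}
 \abs g\leq K,\quad dd^cg\geq-K\omega_j,\quad\pm\eta\leq K\omega_j,\quad\cK(\varphi)\leq K.
\end{equation}
The use of an auxiliary Monge--Amp\`ere equation below comes from \cite[Section 5]{CC21I}; see also \cite[Section 5]{PTT23}.

\begin{prop}\label{prop:C0}
For every $\delta>0$ we have $\abs\varphi+\abs G\leq C-\delta\rho$, where $C$ depends only on $K$ and $\delta$. We also have $\abs\varphi+\abs G\leq C'$, where $C'$ depends only on $K$ and $\beta$.
\end{prop}
\begin{proof}
Put $\nu=e^{-g}\mu_{\beta,j}$. Take $\sigma=\rho$ for the first statement and $\sigma=0$ for the second. Since $a_i\geq-1$, in both cases the density of $e^{\delta\sigma}\nu$ is bounded in some $L^p$, $p>1$, for every $\delta>0$. Also $\nu\geq ce^{N_0\rho}dV$ for fixed $c,N_0>0$.

Put $\lambda=K+2$ and fix $N>2(K+\lambda)^n$. The set $\{G-\lambda\varphi\geq R\}$ is contained in $\{G\geq R/2\}\cup\{\varphi\leq-R/2\lambda\}$. The first of these has $\nu$-measure at most $e^{-R/2}$, so both have uniformly small volume for large $R$. The bound for $H_0(\varphi)$ makes $\MA(\varphi)$ uniformly absolutely continuous with respect to $dV$. So there is a uniform $R$ such that $\{G-\lambda\varphi\geq R\}$ has $\MA(\varphi)$-measure at most $1/N$.

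Let $\zeta$ be a smooth increasing function, equal to $0$ on $(-\infty,R]$ and to $1$ on $[R+1,\infty)$. Let $\psi\in\cH_j$ solve
\begin{equation*}
 \MA(\psi)=b^{-1}\bigl(1+N\zeta(G-\lambda\varphi)\bigr)\MA(\varphi),\qquad\sup\psi=0.
\end{equation*}
The normalizing constant satisfies $1\leq b\leq2$. Where $G-\lambda\varphi\geq R+1$, the arithmetic--geometric mean inequality gives
\begin{equation*}
 \Delta_\varphi(G-\lambda\varphi+\psi)\geq-n(K+\lambda)+n(N/2)^{1/n}>0.
\end{equation*}
So $G-\lambda\varphi+\psi$ attains its maximum elsewhere, and
\begin{equation}\label{eq:Gupper}
 G\leq R+1+\lambda\varphi-\psi\leq R+1-\psi.
\end{equation}

Next we bound $e(\psi)$. For $0<a<1$, expanding $\MA(a\psi)$ gives $-E(a\psi)\leq a(C+na\,e(\psi))$. Apply \eqref{eq:dual} with $v=a\psi$:
\begin{equation*}
 e(\psi)\leq(N+1)\int(-\psi)\MA(\varphi)\leq(N+1)\bigl(K/a+C+na\,e(\psi)\bigr).
\end{equation*}
The choice $a^{-1}=2n(N+1)$ gives $e(\psi)\leq C$.

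By \eqref{eq:Gupper}, both $\MA(\varphi)$ and $\MA(\psi)$ are at most $Ce^{-\sigma}\cdot e^{-\psi}e^{\sigma}\nu$. By Lemma~\ref{lem:skoda}, the density of $e^{-\psi}e^\sigma\nu$ is bounded in some $L^p$, $p>1$. Lemma~\ref{lem:barrier}(1) then shows $\varphi,\psi\geq\delta\sigma-C_\delta$. With \eqref{eq:Gupper} we get $G\leq C_\delta-\delta\sigma$.

For the lower bound, let $\delta'=(\lambda+1)\delta\leq1$. Proposition~\ref{prop:kolodziej} gives a uniformly bounded $\psi'\in\cH_j$ with $\MA(\psi')\geq c\,e^{\delta\sigma}\nu$, where $c>0$ is uniform. The function $h=G+\lambda\varphi-\psi'-\delta'\sigma$ attains its minimum at a point where $\sigma$ is finite. There
\begin{equation*}
 0\leq\Delta_\varphi h\leq C-\tr_\varphi\omega_{\psi'}\leq C-n(c\,e^{\delta\sigma-G})^{1/n}.
\end{equation*}
So $G\geq\delta\sigma-C$ at that point. Since $\varphi\geq\delta\sigma-C_\delta$, it follows that $h\geq-C$. Therefore $G\geq\delta'\sigma-C$ everywhere.
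\end{proof}

\section{Interior estimates of higher order}\label{sec:higher}
These estimates are those of Chen and Cheng \cite{CC21I}, combined with P\u aun's treatment of singular densities \cite{Pau08}. We include the proofs because $\varphi$ and $G$ are not uniformly bounded.

\begin{lem}\label{lem:Lq}
Put $T=\tr_{\omega_Y}\omega_\varphi$. For every $q\geq2$ and every compact subset of $X^\circ$, the $L^q$-norm of $T$ on this set is bounded independently of $j$ and $\beta$.
\end{lem}
\begin{proof}
Write $\log(\omega_\varphi^n/\omega_Y^n)=G+f^+-f^-$. Here $f^-$ contains $g$ and the factors of $\mu_{\beta,j}$ with negative exponent. Both $f^\pm$ are uniformly bounded above, locally uniformly bounded on $X^\circ$, and satisfy $dd^cf^\pm\geq-C\omega_Y$.

Let $\Delta_Y$ be the Laplacian of $\omega_Y$, and put $T'=\tr_\varphi\omega_Y\geq1/T$. We have $T^{-1}\Delta_Yf^-\leq\Delta_\varphi f^-+CT'$. So the Aubin--Yau inequality gives
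\begin{equation*}
 \Delta_\varphi(\log T+f^-)\geq T^{-1}\Delta_YG-CT'.
\end{equation*}
For a large constant $\lambda$, define on $X^\circ$
\begin{equation*}
 h=\log T+f^--(q+1)G-\lambda(\varphi-\rho),\qquad z=qG+\lambda(\varphi-\rho)-f^+.
\end{equation*}
Then $e^{qh}T^{-1}\omega_\varphi^n=e^{(q-1)h-z}\omega_Y^n$. Since $dd^c(\varphi-\rho)\leq\omega_\varphi-\omega_Y$, we have $q\Delta_YG\geq\Delta_Yz-\lambda T-C$. Also $\Delta_\varphi G\leq C+CT'$. For large $\lambda$ it follows that
\begin{equation*}
 \Delta_\varphi h\geq(qT)^{-1}\Delta_Yz+T'-C_1.
\end{equation*}
Multiply by $e^{qh}\omega_\varphi^n$ and integrate. There are no boundary terms, because the factor $e^{q\lambda\rho}$ vanishes to high order along $\bigcup D_i$. Completing a square and using $\abs{\partial h}_Y^2\leq T\abs{\partial h}_\varphi^2$, we get
\begin{align*}
 \frac1q\int e^{(q-1)h-z}\Delta_Yz\,\omega_Y^n
 &=\frac1q\int e^{(q-1)h-z}\bigl(\abs{\partial z}_Y^2-(q-1)\RePart\la{\partial h,\partial z}_Y\bigr)\omega_Y^n\\
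 &\geq-\frac q4\int e^{qh}\abs{\partial h}^2_\varphi\,\omega_\varphi^n.
\end{align*}
On the other hand, $\int e^{qh}\Delta_\varphi h\,\omega_\varphi^n=-q\int e^{qh}\abs{\partial h}_\varphi^2\omega_\varphi^n$. Hence
\begin{equation}\label{eq:Tprime}
 \int e^{qh}(T'-C_1)\omega_\varphi^n\leq0.
\end{equation}
We have $T\leq n(T')^{n-1}\omega_\varphi^n/\omega_Y^n$. By Proposition~\ref{prop:C0} with small $\delta$,
\begin{equation*}
 e^h\leq n(T')^{n-1}e^{f^+-qG-\lambda(\varphi-\rho)}\leq C(T')^{n-1}.
\end{equation*}
So $h$ is bounded above on $\{T'\leq C_1+1\}$, and \eqref{eq:Tprime} gives $\int e^{qh}\omega_\varphi^n\leq C$. On compact subsets of $X^\circ$, $e^h$ is comparable to $T$ and $\omega_\varphi^n$ is comparable to $dV$.
\end{proof}

\begin{prop}\label{prop:higher}
Suppose that, in addition to \eqref{eq:data}, $g$ and $\eta$ are bounded in $C^\infty_\loc(X^\circ)$. Then $\varphi$ is bounded in $C^\infty_\loc(X^\circ)$, and $\omega_\varphi$ is locally uniformly positive there. The bounds do not depend on $j$ or $\beta$. For fixed $j$, $\beta$ and $g$, and for $\eta$ bounded in $C^\infty(Y)$, such bounds hold on all of $Y$.
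\end{prop}
\begin{proof}
Work in a coordinate ball $\{\abs x<2\}\Subset X^\circ$. Let $T$ and $T'$ now be the traces relative to the Euclidean metric. Subtracting a local potential of $\eta$ from $G$, we obtain a bounded function $P$ with
\begin{equation*}
 \det\omega_\varphi=e^{P+y},\qquad\Delta_\varphi P=-\bar\eta,
\end{equation*}
where $y$ is bounded in $C^\infty$. The Ricci form of $\omega_\varphi$ is $-dd^c(P+y)$. In an $\omega_\varphi$-unitary frame, Bochner's formula reads
\begin{equation*}
 e^{-P/2}\Delta_\varphi\bigl(e^{P/2}\abs{\partial P}^2\bigr)
 =\abs{P_{kl}+\tfrac12P_kP_l}^2+\abs{P_{k\bar l}}^2-y_{k\bar l}P_{\bar k}P_l-\tfrac12\bar\eta\abs{\partial P}^2.
\end{equation*}
Differentiating the determinant twice gives $\Delta_\varphi T\geq-T\abs{P_{k\bar l}}-C$. Therefore $u=e^{P/2}\abs{\partial P}^2+T+1$ satisfies
\begin{equation*}
 \Delta_\varphi u\geq-\Gamma u,\qquad\Gamma=C(1+T+T').
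\end{equation*}
Since $T'\leq CT^{n-1}$, Lemma~\ref{lem:Lq} bounds $\Gamma$ in every $L^q$. Caccioppoli's inequality for $P$ bounds $u$ in $L^1$ on the unit ball.

We now argue as in \cite[Theorem 9.20]{GT01}. Put $v=(1-\abs x^2)^{8n}u$. On the upper contact set of $v$ in the unit ball we have $\abs{Dv}\leq v/(1-\abs x)$. Hence, on this set,
\begin{equation*}
 \Delta_\varphi v\geq-C\Gamma v^{1-1/4n}u^{1/4n}.
\end{equation*}
The determinant of $\omega_\varphi$ is bounded above and below. So the Alexandrov--Bakelman--Pucci estimate gives
\begin{equation*}
 \sup v\leq C(\sup v)^{1-1/4n}\norm\Gamma_{L^{4n}}\norm u_{L^1}^{1/4n}.
\end{equation*}
Thus $T$ and $\abs{\partial P}$ are bounded on a smaller ball. The metric is uniformly equivalent to the Euclidean one there, and its determinant is uniformly Lipschitz. Wang's estimate \cite{Wan12} gives a $C^{2,\alpha}$-bound. Schauder estimates for the two equations give bounds of all orders.

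For fixed $j$ and $\beta$, repeat the proof of Lemma~\ref{lem:Lq} with $\rho$ replaced by $0$. Use $\omega_j\geq j^{-1}\omega_Y$ and the second part of Proposition~\ref{prop:C0}. The local argument then applies near every point of $Y$.
\end{proof}

\section{Approximate proximal points by Leray--Schauder degree}\label{sec:degree}
Fix $\tau\geq1$ and a standard $\psi_0$. On $Y$ we replace \eqref{eq:path} by
\begin{equation*}
 g_j:=\tau^{-1}\psi_0^j,\qquad\xi_j:=\theta+\Lambda\omega_j,\qquad\eta_{s,j}:=s\xi_j-(\Lambda+\tau^{-1})\omega_j.
\end{equation*}
We write $(\ast)_{s,j}$ for the system \eqref{eq:system} with these data.

\begin{prop}\label{prop:degree}
Suppose that $M$ is bounded below, and let $\delta>0$. For every sufficiently small $\beta>0$ there is $p\in\cR$ such that
\begin{gather}
 M(p)+\tau^{-1}\cJ(p,\psi_0)\leq\inf_{\cE^1}\bigl(M+\tau^{-1}\cJ(\cdot,\psi_0)\bigr)+\delta,\label{eq:almostmin}\\
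 S(\omega_p)-\bar S=\tau^{-1}(\tr_p\omega_{\psi_0}-n)-\beta\Delta_p\rho\quad\text{on }X^\circ.\label{eq:peq}
\end{gather}
Moreover, $p$ is a limit in $C^\infty_\loc(X^\circ)$ of solutions $\varphi_j$ of $(\ast)_{1,j}$ with $\cK(\varphi_j)\to\cK(p)$.
\end{prop}
\begin{proof}
\emph{Step 1. An a priori bound.} Fix $\beta$. Let $\varphi_j$ solve $(\ast)_{s_j,j}$ for a sequence $j\to\infty$, with $\cK(\varphi_j)$ bounded. By Propositions~\ref{prop:C0} and~\ref{prop:higher}, $\varphi_j$ and $G_j$ are uniformly bounded. After passing to a subsequence, $s_j\to s$, and $\varphi_j\to p$ both tightly and in $C^\infty_\loc(X^\circ)$. The densities of $\MA(\varphi_j)$ are dominated by a fixed function in some $L^q$, $q>1$. Hence $\cK(\varphi_j)\to\cK(p)$.

The function $F_p-\beta\rho+g=\lim G_j$ is bounded, so $p\in\cR$. For the pair $(g,\eta_s)$, the limiting equation is
\begin{equation*}
 Q(p)=\beta\Delta_p\rho\geq-\beta\tr_p\omega.
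\end{equation*}
Proposition~\ref{prop:comparison} therefore gives, for every standard $\psi$,
\begin{equation}\label{eq:defect}
 M_s(p)\leq M_s(\psi)+n\beta\bigl(L_\psi+e(p)\bigr).
\end{equation}
Take $\psi=\psi_0$, and use Lemma~\ref{lem:path} and \eqref{eq:e}. For small $\beta$ the term $n\beta e(p)$ is absorbed. We obtain $\cK(p)\leq K_0-1$, where $K_0$ depends only on $\tau$ and $\psi_0$. In particular $K_0$ is independent of $\beta$ and of the bound assumed for $\cK(\varphi_j)$.

Fix such a $\beta$. It follows that, for large $j$, no solution of any $(\ast)_{s,j}$ has $\cK=K_0$.

\emph{Step 2. The compact map.} For $P\in C^{3,\alpha}(Y)$, the Aubin--Yau theorem gives a unique K\"ahler potential $\varphi_P\in C^{5,\alpha}(Y)$ with
\begin{equation*}
 \MA(\varphi_P)=e^{(\Lambda+\tau^{-1})\varphi_P+P-g_j}\mu_{\beta,j}.
\end{equation*}
It depends continuously on $P$. For bounded $P$, it is bounded in $C^{5,\alpha}$ and its metric is uniformly positive. Let $\mathcal T(P)$ be the solution of
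\begin{equation*}
 \Delta_{\varphi_P}\mathcal T(P)=\tr_{\varphi_P}\xi_j-\bar\xi_j,\qquad\int\mathcal T(P)\,dV=0.
\end{equation*}
This map gains two derivatives, so it is continuous and compact on $C^{3,\alpha}(Y)$. If $P=s\mathcal T(P)$, then $P$ is smooth by elliptic regularity. In that case $\varphi_P-\sup\varphi_P$ solves $(\ast)_{s,j}$ with $G=(\Lambda+\tau^{-1})\varphi_P+P$. By the last part of Proposition~\ref{prop:higher}, there is $R_j$ such that all these $P$ with $\cK(\varphi_P)\leq K_0$ satisfy $\norm P_{C^{3,\alpha}}<R_j$. Put
\begin{equation*}
 \mathscr U_j:=\{P:\cK(\varphi_P)<K_0,\ \norm P_{C^{3,\alpha}}<R_j\}.
\end{equation*}
For large $j$, Step~1 shows that $I-s\mathcal T$ has no zero on $\partial\mathscr U_j$.

\emph{Step 3. The degree.} At $s=0$ the only zero is $P=0$. Compare the corresponding potential, by the maximum principle, with the solution of $\MA(u)=\text{const}\cdot\mu_{\beta,j}$. This bounds it above, uniformly in $j$. So its Monge--Amp\`ere measure is at most $C\mu_{\beta,j}$, and $\cK$ is bounded along this sequence. By Step~1, $0\in\mathscr U_j$ for large $j$. Homotopy invariance of the Leray--Schauder degree \cite[Section 8]{Dei85} now gives
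\begin{equation*}
 \deg(I-\mathcal T,\mathscr U_j,0)=\deg(I,\mathscr U_j,0)=1.
\end{equation*}
Hence $(\ast)_{1,j}$ has a solution with $\cK<K_0$.

Let $p$ be a limit of these solutions, as in Step~1. Its equation is \eqref{eq:peq}. Choose beforehand a standard $\psi$ with $M_1(\psi)\leq\inf M_1+\delta/2$. Since $e(p)$ is bounded independently of $\beta$, \eqref{eq:defect} gives \eqref{eq:almostmin} for small $\beta$.
\end{proof}

\section{Proof of the main theorem and the canonically polarized case}\label{sec:conclusion}
\subsection{Existence and regularity}
\begin{proof}[Proof of Theorem \ref{thm:main}, parts $(1)$ and $(2)$]
A singular cscK metric has $Q=0$ for the pair $(0,\theta)$. By Proposition~\ref{prop:comparison} and Lemma~\ref{lem:density}, its potential minimizes $M$.

Now suppose that $M$ is bounded below, and let $\psi_k$ be standard potentials. Choose $\tau_k\geq k$ so large that $\psi_k^j/\tau_k\to0$ in $C^0(Y)$ and in $C^\infty_\loc(X^\circ)$ as $k\to\infty$, uniformly in $j$. Let $p_k$ be given by Proposition~\ref{prop:degree} for $\psi_k$, $\tau_k$ and $\delta=1/(k\tau_k)$, with $\beta_k\to0$.

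Suppose that $\cK(p_k)\leq K$. Then Proposition~\ref{prop:higher} and the first part of Proposition~\ref{prop:C0} apply to the smooth approximants of $p_k$, with constants depending only on $K$. A subsequence of $p_k$ converges in $L^1$ and in $C^\infty_\loc(X^\circ)$ to a potential $\varphi$. It has finite energy, because $E$ is upper semicontinuous. By \eqref{eq:peq} its scalar curvature is $\bar S$, and
\begin{equation}\label{eq:final}
 \abs\varphi+\abs{F_\varphi}\leq C_{\delta}-\delta\rho\qquad\text{for every }\delta>0.
\end{equation}
So $\omega_\varphi$ is a singular cscK metric. Its local bounds and the constants $C_\delta$ depend only on $K$. It remains to bound $\cK(p_k)$ in our two situations.

Assume that $M$ has a minimizing sequence with bounded $J_\omega$. Then $\inf M>-\infty$ by Lemma~\ref{lem:entropy} and \eqref{eq:e}. Take $\psi_k=\psi_0$ fixed. Testing \eqref{eq:almostmin} on the minimizing sequence gives
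\begin{equation*}
 M(p_k)+\tau_k^{-1}\cJ(p_k,\psi_0)\leq\inf M+C\tau_k^{-1}.
\end{equation*}
So $\cJ(p_k,\psi_0)$ and $M(p_k)$ are bounded. By Lemma~\ref{lem:entropy} and \eqref{eq:e}, so is $\cK(p_k)$. This proves (1).

Next let $u$ be any minimizer, with $\sup u=0$. Take standard $\psi_k\to u$ strongly. Testing \eqref{eq:almostmin} on $u$ gives
\begin{equation*}
 \tau_k\bigl(M(p_k)-M(u)\bigr)+\cJ(p_k,\psi_k)\leq\cJ(u,\psi_k)+1/k\longrightarrow0.
\end{equation*}
Both terms on the left are nonnegative. By Proposition~\ref{prop:E1}, $p_k\to u$ strongly, and $M(p_k)\to\inf M$. So $\cK(p_k)\leq C(1+J_\omega(u))$ for large $k$. The limit $\varphi$ above is $u$. This proves (2), with estimates depending only on an upper bound for $J_\omega(u)$.
\end{proof}

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem \ref{thm:main}, part $(3)$]
Let $\varphi_t$ be the psh geodesic between two minimizers with supremum zero. By Proposition~\ref{prop:convex}, every $\varphi_t$ is a minimizer. Both $J_\omega(\varphi_t)$ and $\sup\varphi_t$ are bounded. So the local estimates and \eqref{eq:final} hold uniformly in $t$.

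\emph{Step 1. Smoothness.} By convexity in $t$, $\varphi_t(x)$ is locally Lipschitz in $t\in(0,1)$, locally uniformly in $x\in X^\circ$. The difference $\varphi_t-\varphi_{t'}$ solves a linear elliptic equation of fourth order. It is obtained by integrating the linearization of $S$ along the segment, and its coefficients are locally uniformly smooth. So $t\mapsto\varphi_t$ is locally Lipschitz with values in every $C^m_\loc(X^\circ)$.

The form $\Omega=\omega+dd^c\varphi$ satisfies $\Omega^{n+1}=0$ over $X^\circ$. Mollifying in $t$, we see that this means $\ddot\varphi=\abs{\partial\dot\varphi}^2_{\varphi_t}$ in the sense of distributions. Hence $\varphi$ is smooth on $X^\circ\times(0,1)$.

The kernel of $\Omega$ is spanned by $\partial_w+Z$, where $Z$ is a $(1,0)$-vector field tangent to the slices. Up to positive normalizing constants,
\begin{equation*}
 \mathcal N:=\la{dd^cF_{\varphi_t}-\theta}=\abs{\bar\partial Z}^2\MA(\varphi_t),\qquad\la\omega=\abs Z_\omega^2\MA(\varphi_t).
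\end{equation*}
The first identity is classical; see \cite{CT08}. To check it, take holomorphic coordinates which are normal on the slice and in which $Z$ vanishes at the given point. Then differentiate the geodesic equation twice along the slice.

\emph{Step 2. The vanishing of $\mathcal N$.} Fix $0\leq\phi\in C_c^\infty(0,1)$. Put $W=F_{\varphi_t}+r\rho+\Lambda\varphi_t+A$ and $\alpha=(\Lambda+r)\omega-\theta\geq0$. By \eqref{eq:final}, $\chi(W)$ is supported over a compact subset of $X^\circ$. Since $\la\Omega=0$, integration by parts gives
\begin{equation*}
 \int\phi''\!\int\chi(W)\MA(\varphi_t)\,dt\geq\int\phi\int_{X^\circ}\bigl(\chi'(W)\mathcal N-\la\alpha\bigr)dt.
\end{equation*}
The second identity in \eqref{eq:second} holds weakly for the bounded subgeodesics $\max\{\varphi_t,-k\}$. Letting $k\to\infty$, we obtain
\begin{equation}\label{eq:mass}
 \int\phi\int_{X^\circ}\la\alpha\,dt\leq\int\phi''E_\alpha(\varphi_t)\,dt.
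\end{equation}
Since $\int\phi''dt=0$, it follows that
\begin{equation*}
 \int\phi\int_{X^\circ}\chi'(W)\mathcal N\,dt\leq\int\phi''\Bigl(\int(\chi(W)-A)\MA(\varphi_t)+E_\alpha(\varphi_t)\Bigr)dt.
\end{equation*}
Let $r\to0$ and then $A\to\infty$. The integrals $\int(\abs{F_{\varphi_t}}+\abs{\varphi_t})\MA(\varphi_t)$ are bounded, so dominated convergence applies on the right. Using $\int u\MA(u)+E_\omega(u)=(n+1)E(u)$, we see that the bracket tends to
\begin{equation*}
 H(\varphi_t)-E_\theta(\varphi_t)+\Lambda(n+1)E(\varphi_t).
\end{equation*}
This is affine in $t$, because $M(\varphi_t)$ is constant and $E(\varphi_t)$ is affine. Hence $\mathcal N=0$.

\emph{Step 3. The automorphism.} The field $Z$ is holomorphic on each slice. The kernel of the closed form $\Omega$ is involutive, which gives $\partial_{\bar w}Z=0$. So $Z$ is independent of $w$.

By \eqref{eq:mass} with $\omega$ in place of $\alpha$, we have $\int\abs Z^2_\omega\MA(\varphi_t)<\infty$ for almost every $t$. Near a general point of $\supp B$, \eqref{eq:final} gives $\MA(\varphi_t)\geq c\,dV$. So $Z$ is locally square integrable there and extends holomorphically. By normality it extends to $X$. Let $f_w$ be its holomorphic flow.

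The curves $w\mapsto(f_w(x),w)$ are leaves of the kernel. For $x\in X^\circ$, such a curve leaves $X^\circ$ only for a discrete set of $w$. Hence the forms $f_t^*\omega_{\varphi_t}$, for any two values of $t\in(0,1)$, agree outside an analytic set. By \eqref{eq:final} these currents have no divisorial part, so they agree on $X$. In the limit, $f_1^*\omega_{\varphi_1}=\omega_{\varphi_0}$.

Finally, \eqref{eq:final} shows that the order of growth of $\MA(\varphi_t)$ along a prime divisor of $X$ determines its coefficient in $B$. So the flow preserves $B$.
\end{proof}

\subsection{Classes near the canonical class}
We close with a numerical condition under which the theorem applies.

\begin{cor}\label{cor:canonical}
Let $(X,B)$ be log canonical and $\omega$ a K\"ahler form. Suppose that there is $b>0$ such that $b[\omega]-c_1(K_X+B)$ is a K\"ahler class and
\begin{equation*}
 \frac{c_1(K_X+B)\cdot[\omega]^{n-1}}{[\omega]^n}>\Bigl(1-\frac1{n^2}\Bigr)b.
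\end{equation*}
Then the class of $\omega$ contains a singular cscK metric. If $K_X+B$ is ample, this applies to an open neighborhood of $c_1(K_X+B)$.
\end{cor}
\begin{proof}
Changing the metric on $K_X+B$ changes $M$ by a constant. So we may assume $\alpha:=b\omega+\theta\geq0$. Then $M=H+bJ_\omega-J_\alpha$ and $\bar\alpha=bn+\bar S\geq0$. If $\sup u=0$, then $E_\alpha(u)\leq0$. Moreover $-E(u)\leq nJ_\omega(u)+C$, by Aubin's inequality $J\leq n(I-J)$. Hence $J_\alpha\leq n\bar\alpha J_\omega+C$. The hypothesis says exactly that $n\bar\alpha<b$. By Lemma~\ref{lem:entropy}, $M$ is coercive.

For $[\omega]=c_1(K_X+B)$, any $b$ slightly larger than one works, and both conditions are open.
\end{proof}

In the class $c_1(K_X+B)$ itself, the K\"ahler--Einstein metric of Berman and Guenancia is a singular cscK metric. By Theorem~\ref{thm:main}(3), it is the only one up to automorphisms. The corollary thus extends their existence theorem to all nearby K\"ahler classes, with no information needed about the geometry of the cusps.

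\end{document}
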